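\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fj}{\mathfrak j}
\newcommand{\calD}{\mathcal D}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
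\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\title{Quantum unique ergodicity for degenerate Eisenstein series on Chevalley groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove quantum unique ergodicity for the Eisenstein series induced from the trivial representation of any proper non-minimal parabolic subgroup of a simple Chevalley group. As the spectral parameter tends to infinity in regular directions, the mass becomes equidistributed on compact sets. We determine its order of growth, and for every maximal parabolic subgroup we give an asymptotic formula with an explicit constant. The proof combines Ratner's theorem with an uncertainty principle that excludes concentration on closed orbits of proper subgroups.
\end{abstract}

\section{Introduction}
\subsection{Background}
The quantum unique ergodicity problem of Rudnick and Sarnak \cite{RS94} asks whether the mass of eigenfunctions becomes equidistributed at high energy. Luo and Sarnak \cite{LS95} formulated and solved its analogue for the Eisenstein series on the modular surface. Here we treat the degenerate Eisenstein series on groups of higher rank.

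Let $\mathbf G$ be a simple, simply connected Chevalley group. Put $G=\mathbf G(\R)$ and $\Gamma=\mathbf G(\Z)$, and let $K$ be the standard maximal compact subgroup. Fix a proper standard parabolic subgroup $P=MN$ which is not the Borel subgroup. Let $A=\exp\fa$ be the connected center of $M$, and put $r=\dim A$. With the notation of Section~\ref{groups}, the degenerate Eisenstein series is the meromorphic continuation of
\begin{equation}
 E(g,\lambda)=\sum_{\gamma\in(\Gamma\cap P)\backslash\Gamma}e^{\ip{\lambda+\rho_P}{H(\gamma g)}},\qquad \lambda\in\fa^*_{\mathbb C}.
\end{equation}
It is holomorphic on $i\fa^*$. Call $\lambda\in\fa^*$ regular if $\ip{\lambda}{\beta^\vee}\ne0$ for every root $\beta$ of $N$. Fix a compact set $\mathcal C$ of regular unit vectors.

\subsection{Main theorems}
\begin{theorem}\label{main}
Let $\lambda\to\infty$ in $\fa^*$ with $\lambda/|\lambda|\in\mathcal C$. There are numbers $\kappa(\lambda)$, lying between two positive constants, such that for every $\phi\in C_c(\Gamma\backslash G/K)$,
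\[
 \int_{\Gamma\backslash G}\phi(g)|E(g,i\lambda)|^2\,dg=\Bigl(\kappa(\lambda)\int_{\Gamma\backslash G}\phi(g)\,dg+o(1)\Bigr)(\log|\lambda|)^r.
\]
In particular, for compact Jordan measurable sets $\Omega_1,\Omega_2\subset\Gamma\backslash G/K$ of positive volume,
\[
 \frac{\int_{\Omega_1}|E(g,i\lambda)|^2\,dg}{\int_{\Omega_2}|E(g,i\lambda)|^2\,dg}\longrightarrow\frac{\vol\Omega_1}{\vol\Omega_2}.
\]
\end{theorem}

When $P$ is maximal, both directions in $\fa^*$ are regular and we can evaluate the limit of $\kappa(\lambda)$. Let $\varpi$ be the fundamental weight attached to $P$, and write $\rho_P=s_0\varpi$. The residue $R_P$ of $E(g,s\varpi)$ at $s=s_0$ is a positive constant. Put
\begin{equation}\label{aP}
 a_P=\sum_{\beta}\ip{\varpi}{\beta^\vee},
\end{equation}
where $\beta$ runs over the roots of $N$ with $\ip{2\rho_M}{\beta^\vee}\in\{0,1\}$.

\begin{theorem}\label{maximal}
Let $P$ be any maximal parabolic subgroup, with $\mathbf G$ of rank at least two. For $\phi\in C_c(\Gamma\backslash G/K)$,
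\[
 \lim_{t\to\infty}\frac1{\log t}\int_{\Gamma\backslash G}\phi(g)|E(g,it\varpi)|^2\,dg=a_PR_P\int_{\Gamma\backslash G}\phi(g)\,dg.
\]
\end{theorem}

The closest earlier result is due to Zhang \cite{Zh19}. It concerns the parabolic subgroup of type $(n-1,1)$ in $\SL_n$, and gives an error term by means of the explicit Fourier expansion of the Epstein zeta function; see also \cite{CDK23}. Extensions of the Luo--Sarnak theorem for $\SL_2$ are in \cite{Ja94,Ko00,Tr11,KL26}. Our results cover all root systems, and unipotent radicals of any nilpotency class. We obtain no rate of convergence, and for $r>1$ we do not prove that $\kappa(\lambda)$ has a limit.

The proof lifts the measures $|E|^2dg$ to $\Gamma\backslash G$. In higher rank such lifts were constructed by Silberman and Venkatesh \cite{SV07} and Silberman \cite{Si15}, and their limits are invariant under a torus. Since we induce from a character, our limits are invariant under all of $M$, and Ratner's theorem applies. Localized vectors were combined with that theorem by Nelson and Venkatesh \cite{NV21}; see also \cite{ADM25}. It remains to exclude closed orbits of proper subgroups. This is usually done with Hecke operators, and is difficult for large subgroups \cite{dFS26}. We use instead the action of the derived group of $M$ on the normal directions, with a separation of scales borrowed from two-microlocal analysis \cite{FK00}. The same argument controls the nonconstant Fourier coefficients in the cusps.

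Notation is set up in Section 2. In Section 3 we bound the mass from above and below and state the lifted form of the result, Theorem~\ref{haar}. Section 4 contains the microlocal estimates. The main theorems are proved in Section 5.

\section{Preliminaries}
\subsection{Groups}\label{groups}
Let $P_0$ be the Borel subgroup and $G=N_0A_0K$ the Iwasawa decomposition. Write $g=ne^{H(g)}k(g)$ with $H(g)\in\fa_0$. We identify $\fg$ with its dual by the Killing form $\ip{\cdot}{\cdot}$, to which the symbol $\perp$ refers. Let $\Phi_M^+$ and $\Phi_N$ be the sets of positive roots in $M$ and $N$, with half sums $\rho_M$ and $\rho_P$, and put $\rho=\rho_M+\rho_P$. Let $W$ be the Weyl group and $W^M=\{w:w\Phi_M^+>0\}$. For a subgroup $Q$, put $\Gamma_Q=\Gamma\cap Q$.

Let $S$ be the group of real points of the derived group of $M$. It is nontrivial, connected and generated by unipotent one-parameter subgroups. We have $\fm=\fs+\fa$ and $SA\supset A_0$. Let $\fz$ be the centralizer of $\fs$ in $\fg$. Every $S$-stable subspace of $\fg$ is the sum of its intersections with $\fz$ and $\fz^\perp$.

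Elements of $\fg$ act on functions by right differentiation, and $\phi^m(g)=\phi(gm)$. Gradients refer to a left invariant metric on $G$. Let $X_T\subset\Gamma\backslash G$ be the ball of radius $T$ about the identity coset. From now on $\lambda\in\fa^*$ is large, $\lambda/|\lambda|\in\mathcal C$, and $h=|\lambda|^{-1}$. The letter $C$ denotes a constant independent of $\lambda$.

\subsection{Degenerate Eisenstein series}
Let $v$ be a $K$-finite function on $(K\cap P_0)\backslash K$. We say that $v$ has degree at most $R$ if the highest weights of its $K$-types have norm at most $R$. Let $E_0(g,\Lambda,v)$ be the Borel Eisenstein series formed from $e^{\ip{\Lambda+\rho}{H(g)}}v(k(g))$. Its constant term along $P_0$ is
\begin{equation}\label{constant}
 \sum_{w\in W}e^{\ip{w\Lambda+\rho}{H(g)}}(M(w,\Lambda)v)(k(g)).
\end{equation}
The operator $M(w,\Lambda)$ is a product of rank-one operators, one for each $\beta>0$ with $w\beta<0$. With $z=\ip{\Lambda}{\beta^\vee}$, such an operator acts on vectors of weight $2n$ for a circle subgroup of $K$ by
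\begin{equation}\label{rankone}
 \pm\frac{\hat\zeta(z)}{\hat\zeta(z+1)}\prod_{j=1}^{|n|}\frac{2j-1-z}{2j-1+z},\qquad \hat\zeta(z)=\pi^{-z/2}\Gamma(z/2)\zeta(z).
\end{equation}

If $v$ is left $(K\cap P)$-invariant and $\nu\in\fa^*_{\mathbb C}$, then $E(g,\nu,v)=E_0(g,\nu-\rho_M,v)$ is the Eisenstein series induced from $P$. Only the terms with $w\in W^M$ then occur in \eqref{constant}. For $v=1$ we recover $E(g,\nu)$. The poles of these series, with their orders, are those of their constant terms along $P_0$ \cite[I.4.10, IV.1.9]{MW95}.

\begin{lemma}\label{poles}
Let $D(\nu)=\prod_\beta\zeta(1+\ip{\nu-\rho_M}{\beta^\vee})$, the product being over $\beta\in\Phi_N$ with $\ip{\rho_M}{\beta^\vee}\le0$. For $w\in W^M$, the operator $D(\nu)M(w,\nu-\rho_M)$ is holomorphic in any ball of fixed radius about $i\lambda$. If $R\ge|\lambda|$, its norm there on vectors of degree at most $R$ is $O(R^C)$.
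\end{lemma}
\begin{proof}
Consider the roots $\beta>0$ with $w\beta<0$ whose coroots have a given restriction to $\fa^*$. They lie in $\Phi_N$. In the dual Lie algebra, the span of the corresponding root spaces is stable under the negative root vectors of the dual Levi subalgebra, because $w\in W^M$. The lowering operator of a principal $\mathfrak{sl}_2$ in that subalgebra is injective on positive weight spaces. Hence there is an injection $\beta\mapsto\beta'$, defined on those of our roots with $\ip{\rho_M}{\beta^\vee}>0$, which lowers $\ip{\rho_M}{\beta^\vee}$ by one. The zeta factor in the denominator of \eqref{rankone} for $\beta$ cancels the numerator for $\beta'$. The remaining denominators are cleared by $D$. All arguments $z$ have imaginary part of size $|\lambda|$, so the other factors are holomorphic and polynomially bounded.
\end{proof}

For $\sigma\ge1$ and large $|t|$ we use the classical bounds \cite[\S3.11, Theorem~5.17]{Ti86}
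\begin{equation}\label{zeta}
 \frac1{\zeta(\sigma+it)}\ll\log|t|,\qquad\frac{\zeta'}{\zeta}(\sigma+it)\ll\log|t|,\qquad\frac{\zeta'}{\zeta}(1+it)=o(\log|t|).
\end{equation}

\subsection{Coherent states}
Let $\pi$ be the unitary representation induced from the character $e^{i\lambda}$ of $P$, realized on $L^2((K\cap P)\backslash K)$. Put $\|v\|_h=\|(1+h^2\Delta_K)v\|$, where $\Delta_K\ge0$ is the Casimir operator of $K$. Restricting sections to the opposite unipotent radical identifies $\pi$ isometrically with $L^2(\bar\fn)$.

Put $\calD=C_c^\infty(\bar\fn)$ and $c_h=h^{-(\dim N)/4}$. For $u\in\calD$, let $v[u]$ be the section whose value at $e^x$ is $c_hu(x/\sqrt h)$. For $m\in M$, let $(mu)(x)=e^{\ip{\rho_P}{H(m)}}u(\Ad(m^{-1})x)$. This action is unitary and independent of $h$, and
\begin{equation}\label{Maction}
 \pi(m)v[u]=e^{i\ip{\lambda}{H(m)}}v[mu].
\end{equation}

In the coordinate $x$, the operator $\pi(X)$ is the sum of multiplication by $\ip{i\lambda+\rho_P}{\Ad(e^x)X}$ and a vector field whose value at $0$ is the $\bar\fn$-component of $X$. Rescaling gives
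\begin{equation}\label{heis}
 \sqrt h\,\pi(X)v[u]=v[\sigma(X)u+O(\sqrt h)],\qquad X\in\fn+\bar\fn.
\end{equation}
Here $\sigma(X)=\partial_X$ for $X\in\bar\fn$, and $\sigma(X)$ is multiplication by $i\ip{h\lambda}{[x,X]}$ for $X\in\fn$. The error is uniform for $u$ in bounded subsets of $\calD$, on which we also have $\|v[u]\|_h\ll1$. We fix $u_0\in\calD$ of norm one.

\subsection{Invariant measures}
We use the following standard consequence of Poincar\'e recurrence.
\begin{lemma}\label{fixed}
Let $S$ or $SA$ act through an algebraic representation on a real vector space $V$. A finite invariant measure on $V/\{\pm1\}$ or on $\mathbb P(V)$ is carried by the fixed points.
\end{lemma}
\begin{proof}
The group is generated by finitely many one-parameter subgroups which are unipotent or diagonalizable over $\R$. For such a subgroup every recurrent point is fixed.
\end{proof}

\section{The mass of the degenerate Eisenstein series}
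\begin{proposition}\label{upper}
For $T\ge\log|\lambda|$,
\[
 \int_{X_T}\bigl(|E(g,i\lambda,v)|^2+h^2|\nabla E(g,i\lambda,v)|^2\bigr)\,dg\ll T^r\|v\|_h^2.
\]
\end{proposition}
Applied to derivatives of $v$, this bound extends $v\mapsto E(\cdot,i\lambda,v)$ to a continuous $G$-map on smooth vectors.

\begin{proof}
Let $R\ge|\lambda|$ and $L=\log R$. Take unit vectors $v$ of degree at most $R$ and $\varphi\in L^2(X_L)$, and put
\[
 f(z)=\int E(g,i(\lambda+z),v)\overline{\varphi(g)}\,dg,\qquad z\in\fa^*_{\mathbb C}.
\]
It suffices to show that $|f(0)|^2\ll L^r$. Indeed, we may then decompose $v$ and $h\pi(X)v$ into pieces of degree at most $2^k|\lambda|$ and norm $O(2^{-k}\|v\|_h)$, and take $R=2^ke^T$.

A ball of fixed radius about $\lambda$ lies in one chamber of $\fa^*$. On a chamber, the formation of wave packets of Eisenstein series is a constant multiple of an isometry, by Langlands' theorem \cite[Theorem~7.2]{Ar05}. By duality,
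\begin{equation}\label{bessel}
 \int_{[-1,1]^r}|f(x)|^2\,dx\ll1.
\end{equation}

By Lemma~\ref{poles}, $f_1(z)=D(i(\lambda+z))f(z)$ is holomorphic on any fixed ball. We claim that it is $O(R^C)$ there. Put $Z(\Lambda)=\prod_{\beta>0}z_\beta(z_\beta-1)\zeta(1+z_\beta)$, where $z_\beta=\ip{\Lambda}{\beta^\vee}$. By \eqref{rankone}, $Z(\Lambda)M(w,\Lambda)v$ is entire, and is $O(R^C)$ when $\Re\Lambda$ is bounded and $|\Lambda|\ll R$. In particular $ZE_0$ is entire.

Truncate $E_0$ at $Y=CL\rho^\vee$, which does not change it on $X_L$. By the Maass--Selberg formula \cite[Proposition~15.3]{Ar05}, the inner product of the truncated series at $\Lambda$ and $\Lambda'$ is a constant times
\[
 \sum_{w,w'}\frac{e^{\ip{w\Lambda+w'\bar\Lambda'}{Y}}\,\ip{M(w,\Lambda)v}{M(w',\Lambda')v}}{\prod_{\alpha\text{ simple}}\ip{w\Lambda+w'\bar\Lambda'}{\alpha^\vee}}.
\]
The fixed polynomial denominators can be removed by the maximum principle. Hence $\|ZE_0\|_{L^2(X_L)}\ll R^C$.

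Write $Z=Z_MZ_N$ according to the roots. At $\Lambda=i(\lambda+z)-\rho_M+\epsilon\rho_M$, the factor $Z_M$ is a fixed nonzero entire function of $\epsilon$, and $E_0$ has no pole along $\epsilon=0$. The maximum principle in $\epsilon$ gives $Z_Nf\ll R^C$. The holomorphic function $Z_N/D$ is $O(R^C)$ on fixed balls, and is $\gg1$ at $z=-iC\rho_P$. By subharmonicity, $\log|Z_N/D|$ has $L^1$-norm $O(L)$ on fixed balls. The mean value inequality for $\log|f_1|=\log|Z_Nf|-\log|Z_N/D|$ now proves the claim.

By \eqref{zeta}, $\log\zeta(1+it)=\sum_{p\le|\lambda|}p^{-1-it}+O(1)$ for $|t|\asymp|\lambda|$. Mertens' estimates therefore give
\begin{equation}\label{Dratio}
 |D(i(\lambda+x))/D(i\lambda)|\ll(1+L|x|)^C,\qquad x\in[-1,1]^r.
\end{equation}
Choose large constants $a,n$, with $n$ an integer, and put
\[
 k(x)=e^{-aLx^2}\Bigl(\frac{\sin Lx}{Lx}\Bigr)^n\frac{\sin((2a+n)Lx)}{\pi x}.
\]
Write the last sine as a difference of exponentials and move $[-1,1]$ to the upper and lower unit semicircles, where the resulting kernels are $O(e^{-aL})$. Doing this in each variable gives
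\[
 f_1(0)=\int_{[-1,1]^r}f_1(x)k(x_1)\cdots k(x_r)\,dx+O(R^{-1}).
\]
Divide by $D(i\lambda)$. Since $k(x)\ll L(1+L|x|)^{-n}$, the Cauchy--Schwarz inequality with \eqref{zeta}, \eqref{bessel} and \eqref{Dratio} gives $f(0)\ll L^{r/2}$.
\end{proof}

\begin{proposition}\label{lower}
There is a compact set $\Omega\subset\Gamma\backslash G$ with $\int_\Omega|E(g,i\lambda,v[u_0])|^2dg\gg(\log|\lambda|)^r$.
\end{proposition}
\begin{proof}
Write $v=v[u_0]$, $E=E(\cdot,i\lambda,v)$ and $\Lambda=i\lambda-\rho_M$. Fix a small $\epsilon>0$. Let $\tau$ run over the points of a fixed lattice in $\fa$ such that $-\tau$ is dominant and $|\tau|\le\epsilon\log|\lambda|$. For a nonzero $\psi\ge0$ in $C_c^\infty(\fa_0)$, define on $\Gamma_{N_0}\backslash G$ the function
\[
 \Theta_\tau(g)=\psi(H(g)-\tau)e^{\ip{\Lambda+\rho}{H(g)}}v(k(g)).
\]
Since $\ip{\rho_M}{\tau}=0$, its $L^2$-norm is constant. By \eqref{constant},
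\[
 \int_{\Gamma_{N_0}\backslash G}E\,\overline{\Theta_\tau}=\sum_{w\in W^M}\ip{M(w,\Lambda)v}{v}\int_{\fa_0}\psi(Y-\tau)e^{\ip{w\Lambda+\bar\Lambda}{Y}}\,dY.
\]
The term $w=1$ is a positive constant. For $w\ne1$ we have $|w\lambda-\lambda|\gg|\lambda|$, while $\|M(w,\Lambda)v\|\ll|\lambda|^C$ by Lemma~\ref{poles}. Integration by parts shows that these terms tend to zero.

Let $U_\tau=\supp\Theta_\tau$. For small $\epsilon$, the disjoint union of the $U_\tau$ maps into $X_{\log|\lambda|}$ with bounded multiplicity. To see this, represent its points as $px$, where $p\in P$ has norm $O(h^{-C\epsilon})$ and $x=1+O(\sqrt h)$. Suppose $\gamma px=p'x'$ with $\gamma\in\Gamma$. Then $\gamma$ sends an integral generator of $\bigwedge^{\rm top}\fn$ to an integral vector at distance $o(1)$ from that line. Thus $\gamma\in\Gamma_P$. It follows that $\tau-\tau'$ is bounded, and then that the Levi component of $\gamma$ is bounded. This leaves boundedly many choices modulo $\Gamma_N$.

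For each $\delta>0$ there is a compact set containing $\Gamma ne^\tau$ for all but a proportion $\delta$ of $n\in\Gamma_{N_0}\backslash N_0$, uniformly in $\tau$. By quantitative nondivergence \cite[Theorem~5.2]{KM98}, this holds provided that
\[
 \sup_n\|e^{-\tau}n^{-1}p\|\gg1
\]
for all nonzero integral $p\in\bigwedge^j\fg$, with $n$ in a fixed ball. This condition is satisfied: for some $n$ the component of $n^{-1}p$ in the space of highest weight vectors is $\gg\|p\|$, and $e^{-\tau}$ does not contract that space.

Since $|\Theta_\tau|$ is left $N_0$-invariant, we obtain a compact set $\Omega$ outside whose preimage $\Theta_\tau$ has squared norm $O(\delta)$. The Cauchy--Schwarz inequality gives
\[
 1\ll\int_{U_\tau}1_\Omega|E|^2+\delta\int_{U_\tau}|E|^2.
\]
Sum over $\tau$. By Proposition~\ref{upper}, the second terms contribute $O(\delta(\log|\lambda|)^r)$. Taking $\delta$ small finishes the proof.
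\end{proof}

By these propositions, every weak-$*$ limit of the measures
\begin{equation}\label{lift}
 (\log|\lambda|)^{-r}|E(g,i\lambda,v[u_0])|^2\,dg
\end{equation}
on $\Gamma\backslash G$ is finite and nonzero.

\begin{theorem}\label{haar}
Every weak-$*$ limit of \eqref{lift} is a positive multiple of $dg$.
\end{theorem}
We prove this in Section~\ref{last}, using the estimates of the next section.

\section{Microlocal computations}
Let $\lambda$ run through a sequence with $h\to0$ and $h\lambda\to\xi$. Fix a subgroup $\Gamma'\subset\Gamma$. For each $\lambda$, let $v\mapsto F_v$ be a continuous $G$-map from the smooth vectors of $\pi$ to $C^\infty(\Gamma'\backslash G)$. We abbreviate $v[u]$ to $u$. For a compactly supported function $\phi$, put
\[
 B_\phi(v,v')=\int_{\Gamma'\backslash G}\phi\,F_v\overline{F_{v'}}\,dg,\qquad\mu_h(\phi)=B_\phi(u_0,u_0).
\]
If $\phi$ is Lipschitz, integration by parts gives
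\begin{equation}\label{parts}
 B_\phi(\pi(X)v,v')+B_\phi(v,\pi(X)v')=-B_{X\phi}(v,v').
\end{equation}
Call a sequence $\phi=\phi_h$ of such functions \emph{tame} if $\sqrt h\,B_{|\phi|+|\nabla\phi|}(u,u)\to0$ uniformly on bounded subsets of $\calD$. Sums, absolute values and $M$-translates of tame sequences are tame.

\subsection{Invariance under the Levi subgroup}
\begin{lemma}\label{schur}
Let $B=B_h$ be continuous sesquilinear forms on $\calD$ such that
\[
 B(\sigma(X)u,u')+B(u,\sigma(X)u')\to0\qquad(X\in\fn+\bar\fn)
\]
uniformly on bounded sets. Then $B(u,u')=\ip{u}{u'}B(u_0,u_0)+o(1)$ uniformly on bounded sets.
\end{lemma}
\begin{proof}
Regard $B$ as a distribution in $(x,x')$. Since $\xi$ is regular, the hypothesis says that $B((\partial_j+\partial_j')\Psi)$ and $B((x_j-x_j')\Psi)$ tend to zero for product test functions $\Psi$. Expansion in Fourier series extends this uniformly to bounded sets of test functions.

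The function $\Psi=u\otimes\bar u'-\ip{u}{u'}u_0\otimes\bar u_0$ has integral zero on the diagonal. Hence $\Psi(x,x)=\sum_j\partial_j\psi_j(x)$ with $\psi_j\in\calD$. Choose $\psi\in\calD$ with $\psi(0)=1$. Then $\Psi-\sum_j(\partial_j+\partial_j')\bigl(\psi_j(x)\psi(x-x')\bigr)$ vanishes on the diagonal, so it equals $\sum_j(x_j-x_j')\Psi_j$. All these test functions can be chosen in bounded sets.
\end{proof}

For tame $\phi$, the lemma with \eqref{heis} and \eqref{parts} gives
\begin{equation}\label{scalar}
 B_\phi(u,u')=\ip{u}{u'}\mu_h(\phi)+o(1).
\end{equation}
By \eqref{Maction}, $B_{\phi^m}(u,u')=B_\phi(m^{-1}u,m^{-1}u')$ for $m\in M$. This identity and its derivative give
\begin{equation}\label{invariance}
 \mu_h(\phi^m)=\mu_h(\phi)+o(1)\quad(m\in M),\qquad\mu_h(X\phi)=o(1)\quad(X\in\fm).
\end{equation}

\begin{lemma}\label{spherical}
Let $\phi=\phi_h$ be smooth, compactly supported and right $K$-invariant. Assume that $\phi$ and each of its derivatives are $O(1)$, and that $\int_{\supp\phi}|F_v|^2\ll\|v\|_h^2$. Then $B_\phi(1,1)=\mu_h(\phi)+o(1)$.
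\end{lemma}
\begin{proof}
On $(K\cap P)\backslash K$, put $z(k)=\sqrt h(\Ad(k^{-1})\lambda-\lambda)$. By regularity, $\sqrt h|z|$ is comparable to the distance from the base point. Let $X_j$ be an orthonormal basis of $\mathfrak k^\perp$. In the compact picture,
\[
 T_j:=\sqrt h\bigl(\pi(X_j)-i\ip{\lambda}{X_j}\bigr)=iz_j+\sqrt h\,D_j,
\]
where $D_j$ is a first order operator independent of $h$. The operators $T_j$ preserve bounded families of coherent states.

Let $\mathcal S^n$ consist of the families $v$ satisfying $(\sqrt h\,\partial)^\alpha v\ll_\alpha c_h(1+|z|)^n$ for all $\alpha$. We claim that $B_\phi(u,v)=O(1)$ for $u$ bounded in $\calD$ and $v$ bounded in $\mathcal S^n$, and likewise for each derivative of $\phi$. If $n<-\dim N$, this holds because $\|v\|_h\ll1$. In general put $v_j=-iz_jv/(1+|z|^2)$. Both $v_j$ and $v-\sum T_jv_j$ lie in $\mathcal S^{n-1}$, so the claim follows from \eqref{parts} by induction.

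Choose a bump function $\psi\ge0$ equal to one near zero, and put $v_R=c_h\psi(z/R)$. For fixed $R$ this is a bounded family of coherent states, because $H(e^x)=O(|x|^2)$ for small $x\in\bar\fn$. Moreover $R(c_h-v_R)$ is bounded in $\mathcal S^1$ for $R\geq1$. Put $a_h=\ip{v_1}{c_h}$, so that $a_h\asymp1$. Averaging $v_1$ over $K$ and then using \eqref{scalar}, we find for large fixed $R$ that
\[
 a_hB_\phi(1,1)=B_\phi(v_1,c_h)=B_\phi(v_1,v_R)+O(R^{-1})=a_h\mu_h(\phi)+O(R^{-1})+o(1).
\]
Now let $R\to\infty$.
\end{proof}

\subsection{An uncertainty principle}
The alternating form $\ip{\xi}{[X,Y]}$ has radical $\fm$. A subspace $\mathfrak t\supset\fm$ is \emph{coisotropic} for $\xi$ if $[\xi,X]\perp\mathfrak t$ implies $X\in\mathfrak t$.

\begin{proposition}\label{uncertainty}
Let $V$ be a finite-dimensional real representation of $S$ without nonzero fixed vectors. Let $y:O\to V$ be a smooth map on an $S$-stable open subset of $\Gamma'\backslash G$, with $y(gm)=m^{-1}y(g)$ for $m\in S$. Let $\omega\ge0$ be a tame sequence supported in $O$. Assume that
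\begin{enumerate}
\item[(i)] $\mu_h(\omega)=1$, and $\mu_h(|\omega^m-\omega|)\to0$ for each $m\in S$;
\item[(ii)] $Xy\to L(X)$ uniformly on $\supp\omega$ for each $X\in\fg$, where $L:\fg\to V$ is $S$-equivariant and vanishes on $\fm$.
\end{enumerate}
Then $\ker L$ is coisotropic for $\xi$.
\end{proposition}
\begin{proof}
By \eqref{scalar}, $B_\omega(u,u)\to\|u\|^2$ and $B_{|\omega^m-\omega|}(u,u)\to0$.

We first show that the mass lies where $y=O(\sqrt h)$. Pass to a subsequence along which the distribution of $|y|/\sqrt h$ under $\omega\mu_h$ converges on $[0,\infty]$, and let $a$ be the limiting mass at $\infty$. Choose $R=R_h\to\infty$ so slowly that the mass of $[R^{1/2},R^2]$ tends to zero and the mass of $[R,\infty]$ tends to $a$. Let $\psi$ be smooth, zero on $[0,1]$ and one on $[2,\infty)$. For a smooth function $f$ on the sphere of $V$, put
\[
 \phi=\omega\,f(y/|y|)\,\psi\bigl(|y|/(R\sqrt h)\bigr).
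\]
Since $\sqrt h|\nabla\phi|\ll\sqrt h|\nabla\omega|+R^{-1}\omega$, this sequence is tame. Along a subsequence, $f\mapsto\lim\mu_h(\phi)$ defines a measure of mass $a$ on the sphere. It is $S$-invariant by \eqref{invariance}, (i) and the choice of $R$. Lemma~\ref{fixed} gives $a=0$.

We now work at the scale $\sqrt h$. We may replace $h\lambda$ by $\xi$ in the definition of $\sigma$, at the cost of errors $o(1)$. Then $[\sigma(X),\sigma(Y)]=i\ip{\xi}{[X,Y]}$. For $\theta\in V^*$, define $Z_\theta\in\fn+\bar\fn$ by
\[
 \ip{\xi}{[Z_\theta,X]}=\theta(L(X))\qquad(X\in\fg).
\]
Put $e_\theta=e^{i\theta(y)/\sqrt h}$ and $U_\theta=\exp\sigma(Z_\theta)$. The unitary operator $U_\theta$ preserves $\calD$, and
\[
 U_\theta\sigma(X)=\bigl(\sigma(X)+i\theta(L(X))\bigr)U_\theta.
\]
By (ii), $\sqrt h\,Xe_\theta=(i\theta(L(X))+o(1))e_\theta$ on $\supp\omega$. Thus \eqref{parts} shows that the form $B_{\omega e_\theta}(U_\theta u,u')$ satisfies the hypothesis of Lemma~\ref{schur}. We obtain numbers $b_h(\theta)$ with
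\[
 B_{\omega e_\theta}(U_\theta u,u')=b_h(\theta)\ip{u}{u'}+o(1).
\]

For $m\in S$ we have $e_\theta^m=e_{m\theta}$ and $U_{m\theta}=mU_\theta m^{-1}$. Hence $b_h(m\theta)=b_h(\theta)+o(1)$, by (i). Since $a=0$, the quantity $\limsup_h|b_h(\theta)-1|$ tends to zero with $\theta$. It follows that $b_h(\theta)\to1$ whenever the closure of $S\theta$ contains $0$. For these $\theta$, expanding the square gives
\[
 \int\omega\,|e_\theta F_{U_\theta u}-F_u|^2\,dg\to0\qquad(u\in\calD).
\]

Apply this to two such elements $\theta,\theta'$, in both orders. The functions $e_\theta$ and $e_{\theta'}$ commute and have modulus one. Therefore $B_\omega(u',u')\to0$ for $u'=(U_\theta U_{\theta'}-U_{\theta'}U_\theta)u$, which forces $u'=0$. As $\theta$ may be rescaled, we conclude that $\ip{\xi}{[Z_\theta,Z_{\theta'}]}=0$.

The elements $\theta$ in question span $V^*$. Indeed, their span is $S$-stable and contains all nonzero weight spaces of a split maximal torus, so $S$ acts trivially on the quotient. Consequently $L(Z_\theta)=0$ for every $\theta$. The orthogonal space of $\ker L$ for the alternating form is spanned by $\fm$ and the $Z_\theta$, so $\ker L$ is coisotropic.
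\end{proof}

\section{Proofs of the main theorems}\label{last}
\subsection{Equidistribution}
\begin{proof}[Proof of Theorem~\ref{haar}]
Take $F_v=(\log|\lambda|)^{-r/2}E(\cdot,i\lambda,v)$. Let $\mu_h\to\mu$, and assume $h\lambda\to\xi$. The measure $\mu$ is finite and nonzero, and it is $M$-invariant by \eqref{invariance}.

For $g\in G$, let $\fl_g$ be the Lie algebra of the smallest $\Q$-subgroup of $\mathbf G$ containing $gSg^{-1}$. By Ratner's theorem \cite{Ra91}, each $S$-ergodic component of $\mu$ is the invariant probability measure on a closed orbit $\Gamma gJ$, for a closed connected subgroup $J\supset S$. By the Borel density theorem, the Zariski closure of $\Gamma\cap gJg^{-1}$ contains $gSg^{-1}$. If $\fl_g=\fg$, then $J$ is normal, so $J=G$. Thus it suffices to show that $\fl_g=\fg$ almost everywhere.

The map $\Gamma g\mapsto\Ad(g^{-1})\fl_g$ is $M$-equivariant. By Lemma~\ref{fixed}, its value is normalized by $A_0$ almost everywhere. Let $\mathfrak u_g$ be the Lie algebra of the unipotent radical of our $\Q$-subgroup, and let $p_g$ be a primitive integral generator of its top exterior power. The map $\Gamma g\mapsto\pm g^{-1}p_g$ is also equivariant, so $g^{-1}p_g$ is almost everywhere fixed by $A_0$. A unipotent subgroup normalized by $A_0$ has all its roots in one positive system. The sum of these roots can vanish only if $\mathfrak u_g=0$. Hence the $\Q$-subgroup is reductive almost everywhere.

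There are countably many $\Q$-subgroups. Suppose that $\fl_g=\fl$ on a set of positive measure, where $\fl\neq\fg$ is reductive. Following the linearization method of \cite{DM93}, let $p$ be an integral generator of $\bigwedge^{\rm top}\fl$, let $\Gamma'$ be its stabilizer in $\Gamma$, and put $\eta(g)=g^{-1}p$. Lift $F_v$ and $\mu$ to $\Gamma'\backslash G$. The set
\[
 Y=\{\Gamma'g:\fl_g=\fl,\ A_0\text{ normalizes }\Ad(g^{-1})\fl\}
\]
is $S$-invariant and maps at most two-to-one to $\Gamma\backslash G$. Thus $0<\mu(Y)<\infty$. On $Y$, the vector $\eta(g)$ is fixed by $S$. Choose $\eta_0\in\eta(Y)$ in the support of $\eta_*(\mu|_Y)$.

The set $Y\cap\{|\eta-\eta_0|<1/n\}$ is $S$-invariant and has positive measure. Approximate its normalized indicator function within $1/n$ in $L^1(\mu)$ by a smooth $\omega_n\ge0$ with compact support in $\{|\eta-\eta_0|<1/n\}$. Then $\mu(|\omega_n^m-\omega_n|)\le2/n$ for all $m\in S$. Let $n\to\infty$ sufficiently slowly as $h\to0$, and renormalize. We obtain a sequence $\omega$ satisfying condition (i) of Proposition~\ref{uncertainty}. It is tame by Proposition~\ref{upper}.

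Let $y$ be the projection of $\eta$ to the $S$-stable complement of the fixed vectors. Condition (ii) holds, with $L(X)$ the projection of $-X\eta_0$. Its kernel is $\fj+\fz$, where $\fj$ is the stabilizer of $\eta_0$ in $\fg$. Since $\fl$ is reductive, $\fj$ is conjugate to its normalizer. Thus $\fj$ is a proper reductive algebraic subalgebra containing $\fm$, and $\fj\cap\fj^\perp=0$.

By Proposition~\ref{uncertainty}, $\fj+\fz$ is coisotropic. Its orthogonal space $\mathfrak r=\fj^\perp\cap\fz^\perp$ is stable under $\operatorname{ad}\xi$. Hence $\mathfrak r\subset(\fj+\fz)\cap\fz^\perp\subset\fj$, so $\mathfrak r=0$ and $\fz^\perp\subset\fj$. But the subalgebra generated by $\fz^\perp$ is normalized by both $\fz$ and $\fz^\perp$. It is a nonzero ideal, contrary to the simplicity of $\fg$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{haar} and Lemma~\ref{spherical}, every sequence of parameters has a subsequence along which $(\log|\lambda|)^{-r}|E(g,i\lambda)|^2dg$ tends to a positive multiple of $dg$. Define $\kappa(\lambda)$ by evaluating this measure on one fixed test function of integral one. The theorem follows.
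\end{proof}

\subsection{Nonconstant terms in the cusps}
From now on $P$ is maximal and $\lambda=t\varpi$. Let $Q$ be the standard maximal parabolic subgroup attached to a simple root $\alpha$. Write $U$ for its unipotent radical and $X_\alpha$ for its fundamental coweight.

We recall some reduction theory \cite{Bo69}. A point of $\Gamma_Q\backslash G$ has a representative $ne^Yk$ with $n$ bounded and $\beta(Y)\ge-C$ for all simple $\beta\ne\alpha$. The vector $Y$ is determined up to $O(1)$. Let $e^{-d(g)}$ be the diameter of the torus $\Gamma_U[U,U]\backslash U$ in the metric defined by $g$. Let $\ell(g)$ be the distance from the base point in $\Gamma_QU\backslash G/K$. These functions are Lipschitz, left $U$-invariant and right $K$-invariant, and
\[
 d(g)=\alpha(Y)+O(1),\qquad 1+\ell(g)\asymp1+|Y|,\qquad d(e^{sX_\alpha}g)=d(g)+s.
\]
For a suitable $T_0$, the set $\{d>T_0\}$ injects into $\Gamma\backslash G$. For $T\ge T_0$, put
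\[
 \Omega_Q(\epsilon,T)=\{g\in\Gamma_Q\backslash G:d(g)>T,\ d(g)>\epsilon\ell(g)\}.
\]
If $\epsilon$ is small, these sets cover the complement of $X_{CT}$ as $Q$ varies. Let $E_Q$ denote the constant term along $Q$.

\begin{proposition}\label{cusp}
Fix $\epsilon>0$. If $T\to\infty$ with $t$, then
\[
 \int_{\Omega_Q(\epsilon,T)}|E(g,it\varpi)-E_Q(g,it\varpi)|^2\,dg=o(\log t).
\]
\end{proposition}
\begin{proof}
Apply Section 4 with $\Gamma'=\Gamma_Q$ and $F_v=(\log t)^{-1/2}(E-E_Q)(\cdot,i\lambda,v)$. The metric on a $U$-orbit is at most $O(e^{-d})$ times a fixed one. By the Poincar\'e inequality and Proposition~\ref{upper}, for each $\epsilon'>0$,
\begin{equation}\label{deep}
 \int_{\Omega_Q(\epsilon',T_0)}|F_v|^2\ll\|v\|_h^2,\qquad\int_{\Omega_Q(\epsilon',3\log t)}e^{d}\,|F_v|^2\ll t^{-1}\|v\|_h^2.
\end{equation}
The test functions below are supported in such regions, and they and their gradients are $O(d)$. We tacitly cut them off at $d=4\log t$. By \eqref{deep}, this introduces errors $o(1)$ and makes them tame.

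Fix a smooth nondecreasing $\psi$, zero on $(-\infty,1/2]$ and one on $[1,\infty)$. Put $\chi=\psi(d/T)\psi(d/\epsilon\ell)$, and define $\chi'$ in the same way with $\epsilon/4$ and $T/4$. For $x$ in a compact subset of $G$,
\begin{equation}\label{slow}
 |\chi(gx)-\chi(g)|\ll T^{-1}\chi'(g).
\end{equation}
Since $\epsilon$ and $T$ are arbitrary, Lemma~\ref{spherical} reduces the proposition to the assertion $\mu_h(\chi)\to0$.

Suppose this fails. Push $\chi\mu_h$ forward by $g\mapsto\Ad(g^{-1})\fq$ and pass to a nonzero limit. This limit is $M$-invariant by \eqref{invariance} and \eqref{slow}. By Lemma~\ref{fixed}, it is carried by $\fm+\fn$ and $\fm+\bar\fn$. Let $\fq'=\Ad(g_0^{-1})\fq$ be one of these which has mass $a>0$.

Let $\fg=\bigoplus\fg_j$ be the grading attached to $\fq'=\bigoplus_{j\ge0}\fg_j$, with grading element $X_0\in\fa$. We have $\fg_k=[\fg_1,\fg_{k-1}]$ for $k\ge2$. The $S$-modules $\fg_{\pm1}$ are irreducible and nontrivial, since the Dynkin diagram is connected. Put $V'=\bigoplus_{j<0}\fg_j$. On an open cell, write $g=q(g)e^{x(g)}$ with $q(g)\in Qg_0$ and $x(g)\in V'$. For $m\in M$,
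\[
 q(gm)=q(g)m,\qquad x(gm)=\Ad(m^{-1})x(g).
\]
Also $qe^{sX_0}\in Ue^{sX_\alpha}q$. Define
\[
 \omega(g)=\int_0^\infty\chi\bigl(q(g)e^{-sX_0}\bigr)\,ds,
\]
and define $\omega'$ from $\chi'$. Where $x$ is bounded, these functions have the support and growth properties stated after \eqref{deep}. We have $X_0\omega=\chi(q)$ and $|\omega^m-\omega|\ll T^{-1}\omega'$.

Let $f\in C_c^\infty(V')$ equal one near zero, and write $X_0(f(x))=-\dot f(x)$. Applying \eqref{invariance} to $\omega f(x)$ gives
\[
 \mu_h\bigl(\omega\dot f(x)\bigr)=\mu_h\bigl(\chi(q)f(x)\bigr)+o(1)\longrightarrow a.
\]
The flow of $X_0$ expands $V'$, so we can arrange that $\dot f\ge0$ and that $\dot f>0$ on any given compact subset of $V'\setminus\{0\}$. Thus $x_*(\omega\mu_h)$ is locally bounded on $V'\setminus\{0\}$, and so is $x_*(\omega'\mu_h)$. A subsequence of $x_*(\omega\mu_h)$ therefore converges to a nonzero $M$-invariant Radon measure $\nu$.

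The quotient of $V'\setminus\{0\}$ by the flow is compact, and $\nu$ induces a finite $S$-invariant measure on it. Apply Lemma~\ref{fixed} to the direction of each homogeneous component of $x$. We find that $\nu$ is carried by $S$-fixed vectors. Choose $x_0\in\supp\nu$. Multiply $\omega$ by bump functions of $x$ shrinking sufficiently slowly to $x_0$, and renormalize. Let $y$ be the component of $x$ in $\fz^\perp$. The hypotheses of Proposition~\ref{uncertainty} hold, with $\ker L=\Ad(e^{-x_0})\fq'+\fz$. Hence $\fq'+\fz$ is coisotropic for
\[
 \xi'=\Ad(e^{x_0})\xi=\xi+\sum_{j\ge k}\xi_{-j},\qquad\xi_{-j}\in\fg_{-j}\cap\fz,\quad\xi_{-k}\ne0.
\]
Here $k\ge2$, because $\fg_{-1}\cap\fz=0$.

Let $Z\in\fg_1$. Then $[\xi,Z]$ is orthogonal to $\fq'+\fz$, which contains the centralizer of $\xi'$. So $[\xi,Z]=[\xi',X]$ for some $X\in\fz^\perp$, and coisotropy gives $X\in\fq'$. Comparing positive degrees from the top down shows that $X\in Z+\fg_0$. In degree $1-k$ we now obtain $[\xi_{-k},Z]=0$. Therefore $\xi_{-k}$ is orthogonal to $[\fg_1,\fg_{k-1}]=\fg_k$, a contradiction.
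\end{proof}

\subsection{The constant for a maximal parabolic subgroup}
\begin{proof}[Proof of Theorem~\ref{maximal}]
Write $s=it$ and $E=E(\cdot,s\varpi)$. The longest element of $W^M$ contributes to \eqref{constant} the coefficient
\[
 c(s)=\prod_{\beta\in\Phi_N}\frac{\hat\zeta(\ip{s\varpi-\rho_M}{\beta^\vee})}{\hat\zeta(1+\ip{s\varpi-\rho_M}{\beta^\vee})}.
\]
For fixed $j=\ip{\varpi}{\beta^\vee}$, the numbers $\ip{\rho_M}{\beta^\vee}$ form a union of $\mathfrak{sl}_2$-strings $\{-l,\dots,l\}$. Each string contains exactly one of $0$ and $1/2$, and contributes $\hat\zeta(l+1-js)/\hat\zeta(l+1+js)$. Stirling's formula and \eqref{zeta} give
\begin{equation}\label{phase}
 |c(it)|=1,\qquad-\frac{c'}{c}(it)=(a_P+o(1))\log t.
\end{equation}

Let $P'$ be the standard parabolic subgroup conjugate to the opposite of $P$. For $Q$ as above, put $b=\ip{\varpi_\alpha}{H(g)}$, and write $E_Q=E_Q^0+E_Q^1$ with
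\[
 E_Q^0=e^{\ip{\rho_Q}{H(g)}}\bigl(\delta_{Q,P}\,e^{sb}+\delta_{Q,P'}\,c(s)e^{-sb}\bigr).
\]
For $w\in W^M$, the weight $w\rho_M$ is a nonnegative combination of simple roots. The coefficient of $\alpha$ vanishes only if $w\Phi_M^+$ is the positive system of the Levi subgroup of $Q$. These $w$ give the terms of $E_Q^0$. For all the others the coefficient is at least $1/2$.

This has two consequences. First, for fixed $t$, the function $E-E_Q^0$, its $s$-derivative and their gradients are $O(e^{\ip{\rho}{Y}-d/4})$ on $\Omega_Q(\epsilon,T_0)$. Indeed, $E-E_Q$ decreases rapidly there, and the growth of $E_Q^1$ is bounded by its cuspidal exponents \cite[I.2.12, I.4.1]{MW95}.

Second, let $\mathsf T$ be left translation by $e^{X_\alpha}$, normalized to be unitary on $L^2(\Gamma_QU\backslash G)$. Then $E_Q^1$ is annihilated by a monic polynomial in $\mathsf T$ of degree at most $|W|$ whose roots have modulus at most $e^{-1/2}$. Thus $\mathsf T^nE_Q^1=\sum_{k<|W|}O(e^{-n/4})\mathsf T^kE_Q^1$, uniformly in $t$. Translate down by $\lfloor n/2\rfloor$ and apply Proposition~\ref{upper}. For large $n$ we obtain
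\[
 \int_{\Omega_Q(\epsilon,T_0)\cap\{n\le d\le n+1\}}|E_Q^1|^2\ll e^{-n/4}(n+\log t).
\]
The integral of $|E_Q^0|^2$ over the same set is $O(1)$. Combining these bounds with Proposition~\ref{cusp} and \eqref{deep}, we find that
\begin{equation}\label{tail}
 \int_{\Omega_Q(\epsilon,T)}\bigl||E|^2-|E_Q^0|^2\bigr|=o(\log t)\qquad\text{if }T\to\infty.
\end{equation}

Let $\ell_0$ be the distance from the base point in the quotient of $\Gamma_QU\backslash G/K$ by $e^{\R X_\alpha}$. This quotient has finite volume, and the volume of $\{\ell_0>x\}$ decays exponentially. Put $\chi_Q=\psi(b-C\ell_0-C)$. For $C$ large and $\epsilon$ small, it is supported in $\Omega_Q(\epsilon,T_0)$. In that region, $|b|\ll1+\ell_0$ wherever $\chi_Q\ne1$, and also on the overlap with the region of any other maximal parabolic subgroup. On these sets $(1+|b|)e^{2\ip{\rho_Q}{H(g)}}$ has finite integral. It follows that
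\[
 I(t)=\int_{\Gamma\backslash G}\Bigl(|E|^2-\sum_Q\chi_Q|E_Q^0|^2\Bigr)dg
\]
converges absolutely. If $T\to\infty$ sufficiently slowly, \eqref{tail} and Theorem~\ref{main} give
\begin{equation}\label{Ione}
 I(t)=\int_{X_T}|E|^2+o(\log t)=\bigl(\kappa(\lambda)\vol(\Gamma\backslash G)+o(1)\bigr)\log t.
\end{equation}

We compute $I(t)$ again by Green's identity. Scale the metric on $G/K$ so that $|\varpi|=1$. Then $E$ and $E_Q^0$ have Laplace eigenvalue $s^2$ plus a real constant. For either function, the vector field $J(f)=\bar f\,\nabla\partial_sf-(\partial_sf)\nabla\bar f$ has divergence $2s|f|^2$. By the first consequence above, $J(E)-\sum\chi_QJ(E_Q^0)$ and its divergence are integrable. Since $\Gamma\backslash G/K$ is complete, the divergence has integral zero. Hence
\[
 2sI(t)=\sum_Q\int\nabla\chi_Q\cdot J(E_Q^0).
\]
Direct differentiation gives
\[
 J(E_Q^0)=e^{2\ip{\rho_Q}{H(g)}}\Bigl(-2s\,\delta_{Q,P'}\frac{c'}{c}(s)+O\bigl(t(1+|b|)\bigr)\Bigr)\nabla b.
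\]
Define $V_Q$ by $\int_{\Gamma_Q\backslash G}f(b)e^{2\ip{\rho_Q}{H(g)}}dg=V_Q\int_\R f(b)\,db$. Then $I(t)=-V_{P'}(c'/c)(it)+O(1)$. The opposition involution gives $V_{P'}=V_P$, and Langlands' computation of the residue \cite{La66} gives $V_P=R_P\vol(\Gamma\backslash G)$. Comparing with \eqref{phase} and \eqref{Ione}, we conclude that $\kappa(\lambda)\to a_PR_P$.
\end{proof}

\begin{remark}
The integer $a_P$ counts the $\mathfrak{sl}_2$-strings above, each with weight $j$. For the parabolic subgroup of type $(k,n-k)$ in $\SL_n$, the Clebsch--Gordan formula gives $a_P=\min(k,n-k)$. For the parabolic subgroup of $\Sp_{2n}$ with Levi subgroup $\mathrm{GL}_k\times\Sp_{2(n-k)}$, it gives
\[
 a_P=\min(k,2n-2k+1)+2\lfloor k/2\rfloor.
\]
\end{remark}

\end{document}
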